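\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\SP}{{\mathbb S}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\II}{{\rm II}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\WFh}{\operatorname{WF}_h}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
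\numberwithin{equation}{section}

\title{A fractal Weyl bound for convex obstacles with eclipses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}
\label{int}

We prove a fractal upper bound on the number of scattering resonances of an arbitrary finite family of disjoint strictly convex obstacles. Nothing is assumed about their relative position. Trapped rays may therefore graze the obstacles, in which case the billiard map is singular on the trapped set and diffraction cannot be cut away.

Let $\cO_1,\dots,\cO_J\subset\RR^n$, $n,J\ge2$, be pairwise disjoint compact convex bodies with smooth boundaries and positive definite second fundamental forms $\II$. Put $\cO=\bigcup\cO_j$ and $\Omega=\RR^n\setminus\cO$. Let $\nu$ be the outward unit normal of $\cO$, and $d_0$ the least distance between two obstacles. If $P$ is $-\Delta$ on $\Omega$ with the Dirichlet condition, then
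\[
R(\lambda)=(P-\lambda^2)^{-1}:L^2_{\rm comp}(\Omega)\longrightarrow L^2_{\rm loc}(\Omega),\qquad \Im\lambda>0,
\]
continues meromorphically across the positive real axis. Its poles are the resonances, and the multiplicity $m(\lambda)$ is the rank of the residue. We count them by
\[
N(T,\alpha)=\sum_{|\Re\lambda-T|\le1,\ \Im\lambda>-\alpha}m(\lambda).
\]

The billiard flow $\varphi^t$ moves unit vectors along straight lines and reflects them at $\partial\cO$. A tangent trajectory continues straight on. The trapped set $K\subset\RR^n\times\SP^{n-1}$ is the union of the bounded trajectories.

We also need slightly larger sets. A \emph{reflection} is a triple $b=(y,v,v')$ with $y\in\partial\cO$, $v\in\SP^{n-1}$ and
\begin{equation}
\label{e:refl}
v'=v+2c\,\nu(y),\qquad c=c(b)=-\la v,\nu(y)\ra .
\end{equation}
We allow $c\le 0$. A \emph{ray} is a sequence of reflections $b_k=(y_k,v_k,v_k')$, $k\in\ZZ$, such that $y_k$ and $y_{k+1}$ lie on different obstacles and
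\[
v_k'=v_{k+1}=(y_{k+1}-y_k)/|y_{k+1}-y_k| .
\]
It is an \emph{$\eta$-ray} if the polygon with vertices $y_k$ stays within distance $\eta$ of $\Omega$. Thus an $\eta$-ray may cut through an obstacle to depth $\eta$, and may be reflected at either end of the chord. Let $K_\eta$ be the set of unit tangent vectors of all $\eta$-rays. Then $K_0=K$, and we define $\mu$ by
\begin{equation}
\label{e:mu}
2\mu+1=\lim_{\eta\to0+}\overline{\dim}_B\,K_\eta ,
\end{equation}
where $\overline{\dim}_B$ is the upper box dimension.

\begin{thm}
\label{t:1}
For all $\alpha,\varepsilon>0$,
\begin{equation}
\label{e:main}
N(T,\alpha)=O(T^{\mu+\varepsilon}),\qquad T\longrightarrow\infty .
\end{equation}
If $n=2$, then $2\mu+1$ is the Hausdorff dimension of $K$, which equals its box dimension. If $n\geq3$ and no trapped trajectory is tangent to $\partial\cO$, then $2\mu+1=\overline{\dim}_BK$.
\end{thm}

In the plane the proof also gives
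\begin{equation}
\label{e:expl}
\mu\le \log(J-1)/\log(1+d_0/\varrho_{\max}),
\end{equation}
where $\varrho_{\max}$ is the largest radius of curvature. For $n\ge3$, in the presence of tangencies, we do not know whether \eqref{e:mu} can exceed $\overline{\dim}_BK$. We prove no lower bound.

Fractal bounds on resonances originate in the work of Sj\"ostrand \cite{Sj}. For smooth hyperbolic flows they were developed in \cite{GLZ,SZ,DD}, with refinements near the real axis in \cite{Dy} and, recently, in \cite{Cu,So}. Dyatlov and Galkowski \cite{DG} obtained bounds for smooth flows without hyperbolicity. The closest earlier result is that of Nonnenmacher, Sj\"ostrand and Zworski \cite{NSZ}. They proved \eqref{e:main}, with $\varepsilon=0$ if $K$ has pure dimension, under Ikawa's \emph{no-eclipse condition} \cite{Ik}: no obstacle meets the convex hull of two others. Vacossin \cite{Va} improved their bound in narrow strips for $n=2$, under the same condition. It remains the standing hypothesis of the subject, see for instance \cite{Pe}.

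The condition fails as soon as a line meets three obstacles, so it excludes even a $3\times3$ array of tiny discs. Without it, symbolic sequences are pruned \cite{Ha}, and creeping waves, studied heuristically in \cite{VWR}, can be launched from the trapped set itself. As far as we know, the best bound available for general configurations was the volume bound $O(T^{n-1})$, see \cite{PZ}.

We now describe the proof. The plan is that of \cite{NSZ}. With $h=1/T$, the resolvent is expressed through $(I-\cM)^{-1}$, where $\cM$ quantizes the billiard dynamics. Conjugation by an escape function of size $\log(1/h)$ makes $\cM$ small outside an $h^{1/2}$-neighbourhood of the trapped set. The volume of that neighbourhood controls a determinant, and Jensen's formula finishes the count. In \cite{NSZ} the conjugation is analysed by Egorov's theorem, which is not available at grazing rays.

We use instead an integer valued escape function: the forward lifetime of a point minus its backward lifetime, both measured along pseudo-orbits. This is modelled on Conley's Lyapunov functions \cite{Co}. It makes $\cM$ triangular, and the conjugation then needs only an $L^2$ bound and information on the support of the kernel. No regularity of the dynamics is involved.

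That information has to be accurate at scale $h^{1/2}$, whereas a grazing wave is deflected by angles of order $h^{1/3}$, also into the shadow. However, such a deflection is reproduced, with an error $O(h^{2/3})$, by a reflection with small negative $c$. We make this precise using the corrected Kirchhoff approximation of Melrose and Taylor \cite{MT}. The reflections \eqref{e:refl} form a smooth manifold, across $c=0$, and on it pseudo-orbits can be shadowed by $\eta$-rays.

The abstract setting is given in \S\ref{qr}, and \S\ref{pr} collects the facts on waves that we use. In \S\ref{ef} we construct the escape function and prove an abstract counting theorem. It is applied to obstacles in \S\ref{ap}. The appendix identifies $\mu$ in the plane.

\section{Quantized relations}
\label{qr}

For each small $h>0$ let $Z=Z(h)\subset\RR^{2n}$ be a compact set with a closed relation, written $\rho\to\rho'$. A \emph{chain} of length $m\geq1$ is a sequence $\rho_0\to\dots\to\rho_m$. We denote by $Z_L$ the compact set of midpoints of chains of length $2L$.

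Let $D$ be a disc of radius independent of $h$. Estimates on operators refer to the $L^2$ operator norm and are uniform in $\lambda\in D$.

\begin{defn}
\label{d:q}
A holomorphic family $\cM(\lambda)$, $\lambda\in D$, of operators on $L^2(Z)$ \emph{quantizes} the relation if $\|\cM\|=O(1)$ and
\[
\cM(\lambda)=\cM^\flat(\lambda)+O(h^\infty),
\]
where $\cM^\flat$ is a holomorphic family of Hilbert--Schmidt operators whose kernels vanish at $(\rho',\rho)$ unless some chain leads from $\rho$ to $\rho'$.
\end{defn}

The relation need not be single valued, smooth or hyperbolic.

\section{Preliminaries}
\label{pr}

\subsection{Wave packets}
\label{wp}

Fix $0<\gamma<1/10$ and put
\[
h=1/T,\qquad r_0=h^{\frac12-\frac\gamma2},\qquad r=h^{\frac12-\gamma}.
\]
A \emph{packet} at $\rho=(x,\xi)$ is a function
\[
u(z)=h^{-n/4}e^{i\la z-x,\xi\ra/h}a\big((z-x)/\sqrt h\big),
\]
with $a$ in a bounded subset of the Schwartz class. Its Fourier transform is
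\begin{equation}
\label{e:hat}
\hat u(\zeta)=h^{n/4}e^{-i\la x,\zeta\ra}\hat a\big((h\zeta-\xi)/\sqrt h\big).
\end{equation}
Modulo $O(h^\infty)$ we may cut $u$ off to $|z-x|\le r_0$, or $\hat u$ to $|h\zeta-\xi|\le r_0$. If $\phi_\rho$ is the normalized Gaussian packet, then
\[
\cT f(\rho)=(2\pi h)^{-n/2}\la f,\phi_\rho\ra
\]
is an isometry $L^2(\RR^n)\to L^2(\RR^{2n})$.

We use non-stationary phase in the following form. Suppose that the phase satisfies $|\nabla\Phi|\gtrsim A$ and $\partial^\beta\Phi=O(A\delta^{1-|\beta|})$ for $|\beta|\geq2$, that the amplitude is polynomially bounded in $1/h$, and that each derivative of it costs $\delta^{-1}$. If $A\delta\gtrsim h^{-\gamma/2}$, then the integral is $O(h^\infty)$. The quantities $A$ and $\delta$ may depend on the point.

\subsection{An averaged wave propagator}
\label{aw}

Put $t_0=d_0/20$, and take $R_1$ with $\cO\subset B(0,R_1-2)$. Choose $0<w<\min(t_0,1/2)$ so small that
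\begin{gather}
\label{e:w1}
(R_1+3w)^2<R_1^2+t_0^2,\\
\label{e:w2}
\text{no trajectory of length in $[t_0,2t_0]$ has both ends within $2w$ of $\cO$.}
\end{gather}
The second condition can be met because, by strict convexity, a trajectory leaves the $2w$-neighbourhood of an obstacle in time $O(\sqrt w)$, and cannot return before visiting another obstacle.

Take $0\le\psi\in C_c^\infty((t_0,t_0+w/2))$ with $\int\psi=1$, and put
\[
\Psi(z)=\int\psi(t)e^{itz}dt,\qquad
k_\lambda(\tau)=\frac{\Psi(\lambda-\tau)+\Psi(\lambda+\tau)}{1+\Psi(2\lambda)},\qquad
W(\lambda)=k_\lambda(\sqrt P).
\]
Fix $\beta_0$ with $e^{-t_0\beta_0}\le1/200$. From now on $D$ is the disc with centre $\lambda_0=T+i\beta_0$ and radius $2(\alpha+\beta_0+1)$. For $\lambda\in D$, $\tau\ge0$ and large $T$,
\begin{equation}
\label{e:k}
k_\lambda(\tau)=O(\la\tau-T\ra^{-\infty}),\qquad k_\lambda(\pm\lambda)=1,\qquad\|W(\lambda_0)\|\le1/50 .
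\end{equation}
The operator $W$ is a constant multiple of $\int\psi(t)e^{i\lambda t}\cos(t\sqrt P)\,dt$, so it propagates supports by at most $t_0+w/2$. Modulo $O(h^\infty)$, $W^2$ has the same form with $\psi*\psi$ in place of $\psi$.

All glancing points of our boundary are diffractive. Singularities of the Dirichlet wave equation therefore travel along billiard trajectories \cite[\S\S24.4, 24.5]{Ho}. Taking the Fourier transform in $t$ gives the following standard consequences.

\begin{prop}
\label{p:coarse}
Let $X,X'\subset\overline\Omega$ be compact.

{\rm(i)} If no trajectory with length in $\supp\psi$ joins $X$ to $X'$, then $\one_{X'}W\one_X=O(h^\infty)$.

{\rm(ii)} Let $f$ be bounded in $L^2$ and supported in $X$. Over $\Omega$, the set $\WFh(Wf)$ consists of points $\varphi^t(x,v)$ with $x\in X$, $|v|=1$, $t\in\supp\psi$. If $X\subset\Omega$, we may also require $(x,v)\in\WFh(f)$.

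{\rm(iii)} Let $u,u'$ be packets at $(x,\xi)$ and $\rho'$, with base points in a compact subset of $\Omega$ and $|\xi|=1+O(r_0)$. For $i=1,2$ we have $\la W^iu,u'\ra=O(h^\infty)$, uniformly when $\rho'$ stays a fixed distance away from $\{\varphi^t(x,\xi/|\xi|):t_0\le t\le3t_0\}$.
\end{prop}

Take $\chi\in C_c^\infty(B(0,R_1+w);[0,1])$ equal to $1$ on $B(0,R_1)$. Take $\chi_b\in C_c^\infty(\RR^n;[0,1])$ equal to $1$ within $w$ of $\cO$ and supported within $2w$ of $\cO$. Put $\chi_f=\chi-\chi_b$ and
\begin{equation}
\label{e:Z}
Z=\{(x,\xi):\ \dist(x,\cO)\ge w/2,\ \ |x|\le R_1+2w,\ \ ||\xi|-1|\le r_0\}.
\end{equation}

\begin{lem}
\label{l:loc}
We have $(1-\one_Z)\cT\chi_fW=O(h^\infty)$, and $\|W^*\chi_f\phi_\rho\|^2=O(h^{1/2})$ for $\rho\in Z$.
\end{lem}

\begin{proof}
Up to a uniform $O(h^\infty)$ error, $|k_\lambda(\tau)|^2$ is a multiple of $|\Psi(\lambda-\tau)|^2+|\Psi(\lambda+\tau)|^2$. This is an even function of $\tau$ whose Fourier transform is supported in $|t|\le w/2$. By finite speed of propagation,
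\[
\|W^*\chi_fg\|^2=\|k_\lambda(\sqrt{-\Delta})\chi_fg\|_{L^2(\RR^n)}^2+O(h^\infty)\|g\|^2 ,
\]
with the free Laplacian on the right. Both claims now follow from \eqref{e:hat} and \eqref{e:k}, the first by duality. For the second, note that the integral of $|\hat u|^2$ over a sphere $|\zeta|=\tau$ is $O(h^{1/2})$ for any packet $u$ at $\rho\in Z$.
\end{proof}

\subsection{Scattering by one obstacle}
\label{one}

Let $P_j$ be the Dirichlet realization of $-\Delta$ outside $\cO_j$ alone. For $\tau>0$, $\omega\in\SP^{n-1}$, let $e(z,\tau\omega)$ be the solution of $(\Delta+\tau^2)e=0$ which vanishes on $\partial\cO_j$ and differs from $e^{i\tau\la z,\omega\ra}$ by an outgoing wave. Then \cite[Chapter 9]{Ta}
\begin{equation}
\label{e:spec}
\la F(\sqrt{P_j})u,u'\ra=(2\pi)^{-n}\int F(|\zeta|)\la u,e(\cdot,\zeta)\ra\la e(\cdot,\zeta),u'\ra\,d\zeta ,
\end{equation}
and the same holds with $\overline{e(\cdot,-\zeta)}$ in place of $e(\cdot,\zeta)$. Let $G^\pm_\tau$ be the outgoing and incoming free Green functions. Away from $0$ they are symbols times $e^{\pm i\tau|z|}$, and
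\begin{equation}
\label{e:G}
G^+_\tau(z)-G^-_\tau(z)=c_n\tau^{n-2}\int_{\SP^{n-1}}e^{i\tau\la z,\omega'\ra}d\omega' .
\end{equation}
Writing $\partial_\nu e(y,\tau\omega)=e^{i\tau\la y,\omega\ra}V(y,\omega,\tau)$, Green's formula reads
\begin{equation}
\label{e:green}
e(z,\tau\omega)=e^{i\tau\la z,\omega\ra}-\int_{\partial\cO_j}G^+_\tau(z-y)e^{i\tau\la y,\omega\ra}V(y,\omega,\tau)\,dy .
\end{equation}

The only fine information on diffraction that we need is the following.

\begin{prop}[Melrose--Taylor]
\label{p:MT}
For $\tau\ge1$ and every $\beta$,
\begin{equation}
\label{e:MT}
|\partial^\beta_{y,\omega}V|\le C_\beta\,\tau\big(\tau^{-1/3}+|\la\nu(y),\omega\ra|\big)^{1-|\beta|}.
\end{equation}
Moreover $V=O(\tau^{-\infty})$ on compact subsets of the shadow $\{\la\nu(y),\omega\ra>0\}$.
\end{prop}

Indeed, $V$ is a classical symbol of order one where $\la\nu,\omega\ra<0$, and is rapidly decreasing where $\la\nu,\omega\ra>0$. Near $\la\nu,\omega\ra=0$ it has, by \cite[\S9]{MT}, an asymptotic expansion in $S^1_{2/3,1/3}$,
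\[
V\sim\sum_{l,m\ge0}\tau^{\frac23-\frac{2l}3-m}\,b_{lm}(y,\omega)\,\Theta^{(l)}\big(\tau^{1/3}\zeta_0(y,\omega)\big).
\]
Here the $b_{lm}$ are smooth, $\zeta_0$ is a smooth defining function of the illuminated region, and $\Theta$ is a symbol of order one on $\RR$, rapidly decreasing at $-\infty$. Each term, and each remainder of sufficiently low order, satisfies \eqref{e:MT}.

\section{The escape function and the number of poles}
\label{ef}

We return to the setting of \S\ref{qr}. Fix $A_0>0$ and let $L=\lceil A_0\log(1/h)\rceil$.

\subsection{Construction of the escape function}

Let $n_+(\rho)$ be the largest $m\le L$ for which a chain of length $m$ starts at $\rho$, with $n_+=0$ if there is none. Define $n_-$ in the same way with chains ending at $\rho$. The sets $\{n_\pm\ge m\}$ are compact, and $Z_L=\{n_+=n_-=L\}$. Put
\[
G=n_+-n_- .
\]

\begin{lem}
\label{l:G}
If a chain leads from $\rho$ to $\rho'$, then either $G(\rho')\le G(\rho)-1$, or both points lie in $Z_L$, where $G=0$.
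\end{lem}

\begin{proof}
We have $n_+(\rho)\ge\min(L,n_+(\rho')+1)$. Hence $n_+(\rho')\le n_+(\rho)$, with equality only if both equal $L$. Likewise $n_-(\rho')\ge n_-(\rho)$, with equality only if both equal $L$.
\end{proof}

\begin{lem}
\label{l:conj}
If $\cM$ quantizes the relation, then for each fixed $s\ge1$
\[
\|e^{sG}\cM e^{-sG}-\one_{Z_L}\cM^\flat\one_{Z_L}\|\le Ce^{-s}+O(h^\infty),
\]
with $C$ independent of $s$.
\end{lem}

\begin{proof}
Since $|G|\le L$, the norms of $e^{\pm sG}$ are polynomial in $1/h$. We may thus replace $\cM$ by $\cM^\flat$. Let $\Pi_l=\one_{\{G=l\}}$ and $\cM^{(m)}=\sum_l\Pi_{l-m}\cM^\flat\Pi_l$. By orthogonality $\|\cM^{(m)}\|\le\|\cM^\flat\|$. Lemma \ref{l:G} gives $\cM^{(m)}=0$ for $m<0$ and $\cM^{(0)}=\one_{Z_L}\cM^\flat\one_{Z_L}$. It remains to observe that
\[
e^{sG}\cM^\flat e^{-sG}=\sum_{m\ge0}e^{-sm}\cM^{(m)}.\qedhere
\]
\end{proof}

\subsection{Counting poles}

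Let $D'$ be the disc concentric with $D$ of half the radius.

\begin{thm}
\label{t:2}
Suppose that $\cM$ quantizes the relation, and that $\|\cM\|\le1/8$ at the centre of $D$. For small $h$, $(I-\cM)^{-1}$ is meromorphic in $D$. If $A_1,A_2$ are any holomorphic families of bounded operators, the ranks of the residues of $A_1(I-\cM)^{-1}A_2$ at its poles in $D'$ add up to at most
\[
C\sup_D\|\one_{Z_L}\cM^\flat\|_{\HS}^2 ,
\]
with $C$ an absolute constant.
\end{thm}

\begin{proof}
Put $H=\one_{Z_L}\cM^\flat\one_{Z_L}$. By Lemma \ref{l:conj} we can fix $s$ so that $e^{sG}\cM e^{-sG}=H+E$, with $E$ holomorphic and $\|E\|\le1/4$. With $F=(I-E)^{-1}H$,
\[
e^{sG}(I-\cM)^{-1}e^{-sG}=(I-F^2)^{-1}(I+F)(I-E)^{-1}.
\]
Let $d(\lambda)=\det(I-F(\lambda)^2)$. Then $\log|d|\le\|F\|_{\HS}^2$. At the centre of $D$ we have $\|F\|\le1/3$, so there $\log|d|\ge-2\|F\|_{\HS}^2$. By Jensen's formula, $d$ has at most $C\sup_D\|H\|_{\HS}^2$ zeros in $D'$.

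Near a zero $\lambda_1$ of order $m$, the Gohberg--Sigal factorization \cite[\S C.4]{DZ} gives
\[
(I-F^2)^{-1}=U_1(\lambda)\Big(\Pi_0+\sum_i(\lambda-\lambda_1)^{-m_i}\Pi_i\Big)U_2(\lambda),\qquad\sum_i m_i=m,
\]
with $U_1,U_2$ holomorphic and $\rank\Pi_i=1$ for $i\geq1$. After multiplication by holomorphic families on both sides, the $i$-th term has a residue of rank at most $m_i$.
\end{proof}

\section{Application to convex obstacles}
\label{ap}

\subsection{Reduction to an operator on phase space}

We use the wave group in the manner of Vainberg \cite{Vai}. Let $Z$ be the set \eqref{e:Z}, and let
\[
\cH=L^2(\Omega\cap B(0,R_1+3w)),\qquad M_i=\chi_fW^i:\cH\to\cH,\quad i=1,2 .
\]
Let $Y:L^2(Z)\to\cH$ be the adjoint of $\one_Z\cT|_{\cH}$, and put $\cM_i=Y^*M_iY$. The kernel of $\cM_i$ is
\begin{equation}
\label{e:ker}
(2\pi h)^{-n}\la W^i\phi_\rho,\chi_f\phi_{\rho'}\ra+O(h^\infty).
\end{equation}

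\begin{prop}
\label{p:red}
For small $h$ there are holomorphic families $A_1,A_2,A_3$ and $\cM$ on $D$ such that
\[
R(\lambda)|_{\cH}=A_1(I-\cM)^{-1}A_2+A_3,\qquad
\cM=\cM_1+\cM_2-\cM_1^2+O(h^\infty).
\]
\end{prop}

\begin{proof}
By \eqref{e:k}, the function $(1-k_\lambda(\tau))/(\tau^2-\lambda^2)$ is bounded in $\tau\ge0$ and holomorphic in $\lambda$. The spectral theorem shows that $R-RW$ is holomorphic in $D$. This is first an identity for $\Im\lambda>0$, and it continues to $D$ because $W$ preserves compact supports.

Let $R_0$ be the free resolvent, and let $\chi_0\in C_c^\infty(B(0,R_1-1))$ be equal to $1$ near $\cO$. If $g$ has compact support in $|x|\ge R_1$, then
\[
Rg=(1-\chi_0)R_0g-R[\Delta,\chi_0]R_0g .
\]
Take $g=(1-\chi)Wf$ with $f\in\cH$. At a point $(x,v)\in\WFh(g)$ we have $\la x,v\ra>0$. Otherwise $|x-tv|^2\ge R_1^2+t_0^2$ for $t\geq t_0$, which contradicts Proposition \ref{p:coarse}(ii) and \eqref{e:w1}. Non-stationary phase in the kernel of $R_0$, and Proposition \ref{p:coarse}(ii) once more, now give
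\begin{equation}
\label{e:out}
[\Delta,\chi_0]R_0(1-\chi)W=O(h^\infty),\qquad\chi_fW(1-\chi)W=O(h^\infty)\quad\text{on }\cH .
\end{equation}
Hence $R(I-\chi W+O(h^\infty))$ is holomorphic. Here and below all the error terms are holomorphic operators on $\cH$.

Multiply on the right by $I+\chi_bW$. By \eqref{e:w2} and Proposition \ref{p:coarse}(i), $\chi_bW\chi_b=O(h^\infty)$. Using also $\chi_b=1-\chi_f-(1-\chi)$ and \eqref{e:out},
\[
(I-\chi W)(I+\chi_bW)=I-\chi_fW-\chi_fW\chi_bW+O(h^\infty)=I-M+O(h^\infty),
\]
where $M=M_1+M_2-M_1^2$. Lemma \ref{l:loc} gives $M_i=YY^*M_i+O(h^\infty)$. We conclude that $R(I-E-YY^*M)$ is holomorphic for some $E=O(h^\infty)$. With $Q=(I-E)^{-1}$ and $\cM=Y^*MQY$ we have
\[
(I-E-YY^*M)^{-1}=Q+QY(I-\cM)^{-1}Y^*MQ ,
\]
and the inverses exist at $\lambda_0$ by \eqref{e:k}. This proves both formulas.
\end{proof}

Restriction to $\cH$ does not lower the rank of a residue of $R$, since its kernel is real analytic on the connected set $\Omega\times\Omega$.

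\subsection{Propagation at scale $h^{1/2}$}

Fix $\eta_1>0$. For $\rho,\rho'\in Z$ we write $\rho\to\rho'$ if there is a path with these properties:
\begin{enumerate}
\item it is a segment, or consists of two segments joined by a reflection \eqref{e:refl};
\item its length lies in $[t_0/2,4t_0]$, and it stays within $\eta_1$ of $\Omega$;
\item its initial and final unit tangent vectors are within $r$ of $\rho$ and $\rho'$.
\end{enumerate}
This is a closed relation.

\begin{prop}
\label{p:fine}
For $i=1,2$, the kernel of $\cM_i$ is $O(h^\infty)$, uniformly on the set of pairs for which $\rho\to\rho'$ fails.
\end{prop}

\begin{proof}
Write $\rho=(x,\xi)$, $\rho'=(x',\xi')$, $v=\xi/|\xi|$, $v'=\xi'/|\xi'|$, and let $\ell=x+\RR v$, $\ell'=x'+\RR v'$. By \eqref{e:ker} we have to estimate $\la W^iu,u'\ra$ for packets $u,u'$ at $\rho,\rho'$. Let $\eta_2>0$ be small, to be fixed in Step 5. By Proposition \ref{p:coarse}(iii) we may assume that
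\begin{equation}
\label{e:coarse}
|\rho'-\varphi^t(x,v)|\le\eta_2\quad\text{for some }t\in[t_0,3t_0].
\end{equation}
At most one obstacle $\cO_j$ meets $B(x,5t_0)$. By finite speed of propagation we may replace $P$ by $P_j$, or by the free Laplacian if there is no such obstacle. By \eqref{e:k}, only frequencies $\tau$ with $|h\tau-1|\le r_0$ matter.

\smallskip
\noindent\emph{Step 1: an integral over the boundary.}
Call $(x,v)$ \emph{incoming} if its backward half-line stays at distance at least $w/10$ from $\cO_j$, and \emph{outgoing} if its forward half-line does. The distance to $\cO_j$ is convex along lines, so one of the two half-lines even stays at distance at least $w/2$. By non-stationary phase, uniformly in $y\in\partial\cO_j$, a packet at an incoming point has $O(h^\infty)$ inner product with $G^+_\tau(\cdot-y)$. For an outgoing point the same is true of $G^-_\tau(\cdot-y)$.

If both points are incoming, \eqref{e:spec} and \eqref{e:green} therefore reduce $\la W^iu,u'\ra$ to the \emph{free term}
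\[
(2\pi)^{-n}\int k_\lambda(|\zeta|)^i\,\hat u(\zeta)\overline{\hat u'(\zeta)}\,d\zeta .
\]
If both are outgoing, the conjugate form of \eqref{e:spec} does the same. By \eqref{e:coarse}, the only other possibility is that $\rho$ is incoming and $\rho'$ is outgoing. Then $\la u,e(\cdot,\zeta)\ra=\hat u(\zeta)+O(h^\infty)$, and in $\la e,u'\ra$ we may replace $G^+_\tau$ by \eqref{e:G}. We obtain the free term plus a polynomially bounded superposition, in $\tau$, of integrals
\begin{equation}
\label{e:I}
\iiint e^{i\tau(\la y-x,\omega\ra-\la y-x',\omega'\ra)}\,g(\omega)g'(\omega')V(y,\omega,\tau)\,d\omega\,d\omega'\,dy .
\end{equation}
By \eqref{e:hat}, $g$ and $g'$ may be taken supported within $O(r_0)$ of $v$ and $v'$, and each derivative of them costs $h^{-1/2}$.

\smallskip
\noindent\emph{Step 2: the straight case.}
Integration over $|\zeta|=\tau$ shows that the free term is $O(h^\infty)$ unless
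\begin{equation}
\label{e:str}
|v-v'|+\dist(x',\ell)=O(r_0).
\end{equation}
In \eqref{e:I}, derivatives of $V$ cost at most $h^{-1/3}$. Integration in $\omega$ and $\omega'$ shows that only points $y$ with
\begin{equation}
\label{e:y1}
\dist(y,\ell)+\dist(y,\ell')=O(r_0)
\end{equation}
contribute. Put $a=|v-v'|$, and let $C_0$ be a large constant. If $a\le C_0r_0$, then \eqref{e:y1} implies \eqref{e:str}. In Steps 3 and 4 we assume $a>C_0r_0$.

\smallskip
\noindent\emph{Step 3: integration in $y$.}
A subscript $y$ will denote projection to $T_y\partial\cO_j$. Put $\kappa=\la\nu(y),v\ra$ and $\sigma=10\max(a,\sqrt{r_0})$. We first remove the region $|\kappa|\ge\sigma$, by a smooth cutoff in $\kappa/\sigma$. There $|\la\omega+\omega',\nu\ra|\ge|\kappa|$ and $|\omega-\omega'|\asymp a$. Since $\omega-\omega'\perp\omega+\omega'$,
\[
2|(\omega-\omega')_y|\ge|\la\omega-\omega',\nu\ra|\,|\la\omega+\omega',\nu\ra| .
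\]
Distinguishing whether the normal or the tangential part of $\omega-\omega'$ is larger, we get $|(\omega-\omega')_y|\gtrsim a|\kappa|$. The higher $y$-derivatives of the phase are $O(\tau a)$. By \eqref{e:MT}, derivatives of the amplitude cost $|\kappa|^{-1}$. Non-stationary phase applies with $A=\tau a|\kappa|$ and $\delta=|\kappa|$, because
\[
\tau a\kappa^2\gtrsim r_0^2/h=h^{-\gamma}.
\]

We cut the remaining region into pieces of diameter $r_0$. On each piece, \eqref{e:y1} is still necessary. Non-stationary phase in $y$, with $A=\tau r_0$ and $\delta=r_0$, removes the pieces on which $|(v-v')_y|\gg r_0$. Proposition \ref{p:MT} removes those in the shadow. So \eqref{e:I} is $O(h^\infty)$ unless some $y\in\partial\cO_j$ satisfies \eqref{e:y1} and
\begin{equation}
\label{e:y2}
|(v-v')_y|=O(r_0),\qquad|\la\nu(y),v\ra|=O(a+\sqrt{r_0}),\qquad\la\nu(y),v\ra\le\eta_2 .
\end{equation}
The constant in the first estimate does not depend on $C_0$.

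\smallskip
\noindent\emph{Step 4: an exact reflection.}
Put $\bar v=(v+v')/2$ and $\bar c=\la\nu(y),\bar v\ra$. For large $C_0$ we have $|\la v-v',\nu\ra|\ge a/2$, and $v-v'\perp\bar v$ gives $a\bar c=O(r_0)$. This implies $\bar c=O(\sqrt{r_0})$ when $a\ge\sqrt{r_0}$. When $a\le\sqrt{r_0}$ the same follows from \eqref{e:y2}. Hence
\begin{equation}
\label{e:cbar}
|\bar c|\,(a+|\bar c|)=O(r_0).
\end{equation}
If $a\ge1$, then $\bar c=O(r_0)$ and we put $\tilde y=y$. If $a<1$, we move $y$ along the boundary in the direction $\bar v_y$. The derivative of $\la\nu,\bar v\ra$ in that direction is $\II(\bar v_y,\bar v_y)\gtrsim1$. So we reach a point
\[
\tilde y=y+s\bar v_y+O(s^2),\qquad s=O(|\bar c|),\qquad\la\nu(\tilde y),\bar v\ra=0 .
\]
The vector $\bar v_y$ differs from both $v$ and $v'$ by $O(a+|\bar c|)$. By \eqref{e:cbar}, $\tilde y$ still satisfies \eqref{e:y1}, and $|(v-v')_{\tilde y}|=O(r_0)$. In both cases the reflection $(\tilde y,v,\tilde v')$ satisfies
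\[
\tilde v'=v'+O(r_0),\qquad c\ge-2\eta_2 .
\]
The point $\tilde y$ lies ahead of $x$ and behind $x'$, because $\rho$ is incoming and $\rho'$ is outgoing.

\smallskip
\noindent\emph{Step 5: the path.}
In the case \eqref{e:str}, take the segment of $\ell$ from $x$ to the point nearest $x'$. Otherwise take the two segments of the reflection at $\tilde y$, ending at the points nearest $x$ and $x'$. Properties (1) and (3) hold for small $h$, since $r_0=o(r)$.

Suppose that (2) failed along a sequence with $h\to0$ and $\eta_2\to0$, and pass to a convergent subsequence. In the limit, $\rho'=\varphi^t(x,v)$ with $t\in[t_0,3t_0]$, and this trajectory is reflected at most once. In the straight case $v'=v$, so the trajectory is the limiting segment. In the other case the limiting reflection has $c\ge0$, so the limiting path is again this trajectory. Thus (2) holds far along the sequence, a contradiction. This fixes $\eta_2$.
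\end{proof}

\subsection{Shadowing}

Consider a sequence of reflections $b_k=(y_k,v_k,v_k')$ with consecutive points on different obstacles. Put
\[
c_k=c(b_k),\quad l_k=|y_{k+1}-y_k|,\quad u_k=\frac{y_{k+1}-y_k}{l_k},\quad e_k=|v_k'-u_k|+|v_{k+1}-u_k| .
\]
The next lemma rests on the positivity of the second variation of length, which underlies the theory of dispersing billiards \cite{Si}. The point is that the estimate is uniform across $c=0$.

\begin{lem}
\label{l:sh}
There are $\epsilon_0,\kappa_0,C>0$ with the following property. If $c_k\ge-\epsilon_0$ and $e_k\le\epsilon_0$ for all $k\in\ZZ$, then there is a ray $(\tilde b_k)$ with
\[
|\tilde b_k-b_k|\le C\sup_me^{-\kappa_0|k-m|}e_m .
\]
\end{lem}

\begin{proof}
By compactness it suffices to find the $\tilde b_k$ for $|k|\le N$, with constants independent of large $N$. We impose
\[
\tilde v_k'=\tilde u_k=\tilde v_{k+1}\quad(-N\le k<N),\qquad\tilde v_{-N}=v_{-N},\qquad\tilde v_N'=v_N' .
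\]
In local coordinates there are as many equations as unknowns. Let $z_k=(\dot y_k,\dot v_k,\dot v_k')$ be tangent to the manifold of reflections at $b_k$. The linearized map sends $z$ to the collection $f$ consisting of $\dot v_k'-\dot u_k$, $\dot v_{k+1}-\dot u_k$, $\dot v_{-N}$ and $\dot v_N'$, up to an error $O(\epsilon_0)\|z\|$. We claim that, in $\ell^2$,
\begin{equation}
\label{e:lin}
\|z\|\le C\|f\| .
\end{equation}

Differentiating the definitions, we get
\[
\la\dot v_k'-\dot v_k,\dot y_k\ra=2c_k\II(\dot y_k,\dot y_k),\qquad\la\dot u_k,\dot y_{k+1}-\dot y_k\ra=l_k|\dot u_k|^2 .
\]
Summing by parts and using $c_k\ge-\epsilon_0$,
\begin{equation}
\label{e:en}
\sum_k|\dot u_k|^2+\sum_k\max(c_k,0)|\dot y_k|^2\le C\|f\|\,\|z\|+C\epsilon_0\|z\|^2 .
\end{equation}
This controls $\dot v_k$ and $\dot v_k'$, and it remains to control $\dot y_k$.

Let $q_k$ be the length of the component of $\dot y_k$ orthogonal to $v_k$. It is also the length of the component orthogonal to $v_k'$, since $\la\dot y_k,v_k\ra=\la\dot y_k,v_k'\ra$. Hence
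\[
|q_{k+1}-q_k|\le l_k|\dot u_k|+C\epsilon_0(|\dot y_k|+|\dot y_{k+1}|).
\]
There are $m_0$ and $c_*>0$ such that any $m_0$ consecutive indices include one with $c_k\ge c_*$. Otherwise the polygon would run almost straight for a distance greater than the diameter of $\cO$. It follows that $\sum q_k^2$ is bounded by a multiple of the right hand side of \eqref{e:en}. Finally,
\[
|\dot y_k|\le C(q_k+|\dot v_k|+|\dot v_k'|).
\]
For $|c_k|\ge1/2$ this follows from $q_k\ge|c_k||\dot y_k|$. For $|c_k|<1/2$, let $v_*$ be the tangential part of $v_k$. Differentiating $\la v_k+v_k',\nu\ra=0$ gives $2\II(v_*,\dot y_k)=-\la\dot v_k+\dot v_k',\nu\ra$. Since $\dot y_k$ is a multiple of $v_*$ up to $O(q_k)$, and $\II(v_*,v_*)\gtrsim1$, the estimate follows. Altogether
\[
\|z\|^2\le C\|f\|^2+C\|f\|\,\|z\|+C\epsilon_0\|z\|^2,
\]
which gives \eqref{e:lin} for small $\epsilon_0$.

The linearized map is thus a square band matrix with a uniformly bounded inverse. Conjugating by $e^{2\kappa_0|k-m|}$, with $\kappa_0$ small, shows that the entries of the inverse are $O(e^{-2\kappa_0|k-m|})$. The nonlinear remainder is $O(|z_k|^2+|z_{k+1}|^2)$. The contraction principle therefore applies on the set $|z_k|\le C\sup_me^{-\kappa_0|k-m|}e_m$.
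\end{proof}

\begin{lem}
\label{l:ZL}
Let $\eta>0$. If $\eta_1$ is small and $A_0$ is large, then for small $h$ the set $Z_L$, $L=\lceil A_0\log(1/h)\rceil$, lies within $O(r)$ of $K_\eta$.
\end{lem}

\begin{proof}
Take a chain of length $2L$ with midpoint $\rho$. The corresponding paths fit together up to errors $2r$, at points whose distance from $\cO$ is at least $w/3$. Since $Z$ is bounded and each path has length at least $t_0/2$, only boundedly many consecutive paths are straight. So the reflections which occur include a sequence $b_k$, $|k|\le2N$, with $N\ge L/C$, such that $\rho$ is within $O(r)$ of a tangent vector of the segment $[y_0,y_1]$.

Between $y_k$ and $y_{k+1}$ the paths follow a line up to $O(r)$, and reach distance $w/3$ from $\cO$. By convexity the two points lie on different obstacles. Thus $e_k=O(r)$, and the polygon stays within $\eta_1+O(r)$ of $\Omega$. If $c_k<0$, the path has crossed the obstacle along a chord of depth $\gtrsim c_k^2$. Hence $c_k\ge-C\sqrt{\eta_1}$.

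As $h,\eta_1\to0$, every limit of the shifted sequences $(b_{\pm N+k})_k$ is a $0$-ray. By compactness, $b_{\pm N}$ are within $o(1)$ of vertices of $0$-rays. Use these rays to redefine $b_k$ for $|k|>N$, and apply Lemma \ref{l:sh}. The resulting ray is $o(1)$-close to the new sequence at every index. It is therefore an $\eta$-ray once $\eta_1$ and $h$ are small. For $k=0,1$ we have $|\tilde b_k-b_k|\le Cr+Ce^{-\kappa_0N}$, which is $O(r)$ for large $A_0$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{t:1}.}
We may assume $\varepsilon<1/2$. Take $\gamma=\varepsilon/(4n)$, and choose $\eta$ with $\overline{\dim}_BK_\eta<2\mu+1+\varepsilon$. With $\eta_1$ and $A_0$ as in Lemma \ref{l:ZL},
\[
\vol Z_L\le Cr^{2n-1-2\mu-\varepsilon}.
\]
Let $\cM_i^\flat$ be obtained by restricting the kernel of $\cM_i$ to the pairs with $\rho\to\rho'$. By Propositions \ref{p:red} and \ref{p:fine}, $\cM$ quantizes the relation, with
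\[
\cM^\flat=\cM_1^\flat+\cM_2^\flat-(\cM_1^\flat)^2 .
\]
By \eqref{e:k}, $\|\cM(\lambda_0)\|\le1/8$. Lemma \ref{l:loc} gives
\[
\|\one_{Z_L}\cM^\flat\|_{\HS}^2\le Ch^{-n}\int_{Z_L}\|W^*\chi_f\phi_\rho\|^2d\rho\le Ch^{\frac12-n}\vol Z_L\le Ch^{-\mu-\varepsilon}.
\]
The resonances counted by $N(T,\alpha)$ lie in $D'$, so Theorem \ref{t:2} and Proposition \ref{p:red} yield \eqref{e:main}.

If for arbitrarily small $\eta$ some $\eta$-ray enters the interior of an obstacle, then a limit of shifts of these rays is a $0$-ray tangent to $\partial\cO$. So in the absence of tangent trapped trajectories, $K_\eta=K$ for small $\eta$. The statement for $n=2$ is Proposition \ref{p:dim} below.
\qed

\appendix

\section{The dimension of the trapped set in the plane}

Throughout this appendix $n=2$. We adapt the classical relation between dimension, entropy and Lyapunov exponents \cite{Yo} to orbits which may approach tangencies arbitrarily fast. The facts from ergodic theory that we use are in \cite{Wa}.

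Let $\Sigma_\eta$ be the compact space of $\eta$-rays, with the shift $\sigma$. The \emph{itinerary} of a ray is the sequence of obstacles containing its vertices. A tangency of a trajectory may or may not be listed as a vertex.

Let $\theta_k$ be the angle of $v_k'$, and $\varrho_k$ the radius of curvature at $y_k$. The tangent at $y_k$ has angle $(\theta_{k-1}+\theta_k)/2$ modulo $\pi$. Locally, then, $b_k$ is a smooth function of $(\theta_{k-1},\theta_k)$, also when $c_k=0$. Differentiating the condition that $y_{k+1}-y_k$ is parallel to $v_k'$, we find for $p_k=(-1)^k\dot\theta_k$ the recurrence
\begin{equation}
\label{a:rec}
p_k=A_kp_{k-1}+B_kp_{k+1},\qquad(A_k,B_k)=\frac{(g_k,g_{k+1})}{l_k+g_k+g_{k+1}},\qquad g_k=\frac{\varrho_kc_k}2 .
\end{equation}
On $\Sigma_\eta$ we have $c_k\ge-C\sqrt\eta$, so $|A_k|+|B_k|\le\vartheta<1$ for small $\eta$. Suppose that the vertices $k$ and $k+1$ of two such rays are $\epsilon$-close. By the implicit function theorem, the differences $p_k=(-1)^k(\tilde\theta_k-\theta_k)$ satisfy \eqref{a:rec} with coefficients changed by $O(\epsilon)$.

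\begin{lem}
\label{a:code}
For small $\eta$, an $\eta$-ray is determined by its itinerary. In particular $\Sigma_\eta$ is conjugate to a subshift.
\end{lem}

\begin{proof}
For two $0$-rays with the same itinerary put $Q_k=\la y_k-\tilde y_k,v_k'-\tilde v_k'\ra$. Convexity and $c_{k+1},\tilde c_{k+1}\ge0$ give
\[
Q_{k+1}-Q_k\ge\tfrac12(l_k+\tilde l_k)|v_k'-\tilde v_k'|^2 .
\]
As $Q_k$ is bounded, $v_k'-\tilde v_k'\to0$ for $k\to\pm\infty$. Then $Q_k\to0$ at both ends, so $Q_k\equiv0$ and all the directions agree. They determine the vertices with $c_k>0$, and hence the rays.

By compactness, two $\eta$-rays with the same itinerary are uniformly close when $\eta$ is small. Then \eqref{a:rec} and the maximum principle give $p=0$.
\end{proof}

The maps $t\mapsto B_k/(1-A_kt)$ send the unit disc into $\{|t|\le\vartheta\}$, and so contract the Poincar\'e metric uniformly. Hence the equations
\[
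\Lambda_k^+=\frac{B_k}{1-A_k\Lambda^+_{k-1}},\qquad\Lambda_k^-=\frac{A_k}{1-B_k\Lambda^-_{k+1}},\qquad|\Lambda_k^\pm|\le\vartheta,
\]
define continuous functions on $\Sigma_\eta$, with $|\Lambda_k^+|\asymp|c_{k+1}|$ and $|\Lambda_k^-|\asymp|c_k|$. They are the ratios $p_k/p_{k+1}$ and $p_k/p_{k-1}$ for the solutions of \eqref{a:rec} which decay in the past and in the future, respectively.

For an ergodic measure $\fm$ on $\Sigma_0$, let $H(\fm)$ be its entropy and put
\[
\chi(\fm)=-\int\log\Lambda_0^+\,d\fm .
\]
This is finite exactly when $\log c_0$ is integrable. In that case $\chi$ is the positive Lyapunov exponent. Since reflections preserve area in the space of oriented lines, it also equals $-\int\log\Lambda_0^-\,d\fm$. Define
\[
\delta=\sup\{H(\fm)/\chi(\fm):\ \fm\text{ ergodic on }\Sigma_0,\ \chi(\fm)<\infty\}.
\]
The set is not empty, because a shortest segment between obstacles is a periodic trajectory.

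\begin{prop}
\label{p:dim}
We have $\mu=\delta$ and $\dim_HK=\overline{\dim}_BK=2\delta+1$.
\end{prop}

On $\Sigma_0$ we may take $\vartheta=\varrho_{\max}/(d_0+\varrho_{\max})$, and $H\le\log(J-1)$. This gives \eqref{e:expl}.

\begin{proof}
Since $\dim_HK\le\overline{\dim}_BK\le2\mu+1$, it suffices to prove $\mu\le\delta$ and $\dim_HK\ge2\delta+1$.

\smallskip
\noindent\emph{The upper bound.}
Let $0<\epsilon'<1-\vartheta$. We claim that if the itineraries of two $\eta$-rays agree on $[-m,m']$, then
\begin{equation}
\label{a:prod}
|b_0-\tilde b_0|\le C_{\epsilon'}\prod_{k=0}^{m'}(|\Lambda_k^+|+\epsilon')+C_{\epsilon'}\prod_{k=-m}^{-1}(|\Lambda_k^-|+\epsilon').
\end{equation}
By Lemma \ref{a:code}, the vertices are $\epsilon$-close, with $\epsilon\ll\epsilon'$, except within a bounded distance of the ends of the interval. Suppose that $0\neq|p_0|\ge|p_{-1}|$. The perturbed recurrence shows, by induction, that the ratios $t_k=p_k/p_{k+1}$, $k\ge0$, are defined and obey a perturbed form of the equation for $\Lambda_k^+$. By the contraction property, $|t_k-\Lambda_k^+|\le\epsilon'$ for all but boundedly many $k\in[0,m']$. This bounds $|p_0|$ by the first product. The case $|p_{-1}|>|p_0|$ is symmetric, and \eqref{a:prod} follows.

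Let $s>\delta$ and $f^\pm=-\log(|\Lambda_0^\pm|+\epsilon')$. For small $\eta$ and $\epsilon'$, the pressures of $-sf^\pm$ on $\Sigma_\eta$ are negative. If not, the variational principle gives invariant measures with $H\ge s\int f^\pm$, for a sequence $\eta,\epsilon'\to0$. Entropy is upper semicontinuous on a subshift, and $f^\pm$ increases as $\epsilon'$ decreases. A limit measure is therefore carried by $\Sigma_0$ and satisfies $H\ge-s\int\log\Lambda_0^\pm$. One of its ergodic components contradicts the definition of $\delta$.

Negative pressure means that $\sum_{\mathbf w}\sup_{[\mathbf w]}\prod_k(|\Lambda_k^\pm|+\epsilon')^s<\infty$, where the sum is over all finite words and $[\mathbf w]$ is the cylinder in $\Sigma_\eta$. Given $r>0$, stop each product in \eqref{a:prod} when it first falls below $r$. Only $O(r^{-s})$ future words and $O(r^{-s})$ past words arise in this way, and each pair determines $b_0$ up to $O(r)$. Hence $\overline{\dim}_BK_\eta\le2s+1$.

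\smallskip
\noindent\emph{The lower bound.}
Let $\fm$ be ergodic with $\chi<\infty$, and let $\ell_k$ be the oriented line of the $k$-th segment. Let $S_j$ be the map which reflects the oriented lines meeting $\cO_j$ and fixes the others. Write $c\ge0$ for the cosine of incidence, with $c=0$ for a miss. Near the tangent lines, $c^2$ is the positive part of a smooth function, and $S_j\ell$ is a smooth function of $(\ell,c)$. Therefore
\begin{equation}
\label{a:lip}
|c^2-\tilde c^2|\le C_1d(\ell,\tilde\ell),\qquad d(S_j\ell,S_j\tilde\ell)\le C_1\frac{d(\ell,\tilde\ell)}{\max(c,\tilde c)},
\end{equation}
with $C_1\geq1$. Let $D_m$ be the derivative of the composition of the $m$ reflections that take $\ell_0$ to $\ell_m$.

Fix $\varepsilon>0$. We choose $m$ large, then $\varepsilon'<\varepsilon$ small, then $c_*$ small, and call a vertex \emph{shallow} if $c_k\le c_*$. By the ergodic theorem, the integrability of $\log c_0$, and the Shannon--McMillan--Breiman theorem, this can be done so that the following hold on a set $\cG$ of positive measure, for all $N\ge N_1$:
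\begin{enumerate}
\item[(a)] $\frac1m\sum_{k=0}^{N}\log(2\|D_m\circ\sigma^k\|)\le(\chi+\varepsilon)N$, and likewise in the past;
\item[(b)] at most $\varepsilon'N/(10m)$ of the vertices with $|k|\le2N$ are shallow;
\item[(c)] $\sum_{k\in I}\log(C_1/c_k)\le\varepsilon N$ for all $I\subset[-2N,2N]$ with $\#I\le\varepsilon'N$;
\item[(d)] the cylinder fixed by the itinerary on $[-N,N]$ has measure at most $e^{-2N(H-\varepsilon)}$.
\end{enumerate}
We may also assume that the obstacles containing $y_0$ and $y_1$ are the same for all rays in $\cG$.

Take two rays in $\cG$ with $d(\ell_0,\tilde\ell_0)\le e^{-(\chi+4\varepsilon)N}$, $N$ large. As long as they stay close, list in order the obstacles hit by at least one of them, and apply the corresponding maps $S_j$ to both lines. By \eqref{a:lip}, an obstacle hit by only one of the rays gives a shallow vertex.

Divide the first $N$ vertices of the first ray into blocks of length $m$. By (a) we can choose the offset so that the product of the factors $2\|D_m\|$ over the complete blocks is at most $e^{(\chi+\varepsilon)N}$. Call a block \emph{good} if it is complete and neither ray has a shallow vertex during it. On a good block both lines follow the same smooth map, so their distance grows by a factor at most $2\|D_m\|$. By (b), the other blocks contain at most $\varepsilon'N$ vertices of each ray. By \eqref{a:lip} and (c), they contribute a total factor at most $e^{2\varepsilon N}$. By induction, the lines stay $O(e^{-\varepsilon N})$-close throughout. The same holds in the past.

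The itinerary of the second ray on $[-(1-\varepsilon)N,(1-\varepsilon)N]$ is thus obtained from that of the first by at most $\varepsilon N$ insertions and deletions. This leaves $e^{o(1)N}$ possibilities, where $o(1)\to0$ as $\varepsilon\to0$. By (d), the push-forward of $\fm|_{\cG}$ under $\ell_0$ gives mass at most $e^{-2N(H-o(1))}$ to each set of diameter $e^{-(\chi+4\varepsilon)N}$. By the mass distribution principle,
\[
\dim_H\ell_0(\cG)\ge2(H-o(1))/(\chi+4\varepsilon).
\]
The corresponding segments all cross a fixed strip separating two obstacles. So $K$ contains a bi-Lipschitz image of $\ell_0(\cG)\times[0,1]$. Letting $\varepsilon\to0$ and taking the supremum over $\fm$, we obtain $\dim_HK\ge2\delta+1$.
\end{proof}

\end{document}
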